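\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bM}{{\mathbb M}}
\newcommand{\Qp}{{\overline{\Q}_p}}
\newcommand{\Kbar}{{\overline{K}}}
\newcommand{\Xbar}{{\overline{X}}}
\newcommand{\Rt}{{\widetilde{R}}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cZ}{{\cal Z}}
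\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fU}{{\mathfrak U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dR}{{\rm dR}}
\newcommand{\st}{{\rm st}}
\newcommand{\an}{{\rm an}}
\newcommand{\alg}{{\rm alg}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{Frobenius weights of $p$-adic local systems over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents \pagebreak

\section{Introduction}

Fix a prime $p$, a finite extension $K/\Q_p$ and a smooth, quasi-projective, geometrically connected variety $X$ over $K$. By a local system on $X$ we mean a lisse \'etale $\Qp$-sheaf $\bL$. Its stalk $\bL_x$ at a closed point is a representation of the Galois group of $K(x)$. We call such a representation {\em mixed} if it is de Rham and the eigenvalues of Frobenius on its module $D_{\rm pst}$ are Weil numbers; see \S\ref{sec:types}. The cohomology of an algebraic variety is mixed. A de Rham representation usually is not, as its Frobenius eigenvalues vary in $p$-adic families.

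In \cite{AI} Andreatta and Iovita attach to a semistable local system a filtered log $F$-isocrystal, and they prove that it computes $D_\st$ of the \'etale cohomology. They also raise the prospect that de Rham local systems are potentially semistable. Locally this is now known, by Diao--Moon--Yao for curves \cite{DMY} and by Du in general \cite{Du}. So every de Rham local system carries a Frobenius, and one can ask whether this Frobenius behaves as if $\bL$ came from geometry. Over a finite field that is the content of Deligne's conjecture \cite[1.2.10]{De}. Over $K$ there are many geometrically irreducible local systems which do not come from geometry, for instance those given by generic bounded representations of a Schottky group.

\bigskip
\noindent This article answers the question in four parts.

\bigskip
\noindent 1) The Frobenius eigenvalues are Weil numbers, up to a twist. Nothing is assumed on the reduction of $X$ or of $\bL$, and $X$ need not be proper.

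\begin{theorem}\label{thm:mixed}
a) Let $\bL$ be a local system which is geometrically irreducible or, more generally, has only scalar endomorphisms on $X_\Kbar$. There is a character $\chi$ of $G_K$ such that all stalks of $\bL\otimes\chi$ at closed points are mixed.

b) If a local system $\bL$ is mixed at one closed point, then it is mixed at all closed points, and ${\rm H}^i(X_\Kbar,\bL)$ and ${\rm H}^i_c(X_\Kbar,\bL)$ are mixed for all $i$.

c) Let $x\in X(K)$ and let $\pi_1^\alg$ be the pro-algebraic completion of $\pi_1(X_\Kbar,x)$ over $\Qp$. Every finite dimensional continuous $G_K$-subrepresentation of $\cO(\pi_1^\alg)$ is mixed.
\end{theorem}

In the situation of b) we say that $\bL$ is {\em mixed}. For example, consider a local system on a smooth connected variety over a number field, with one stalk of geometric origin. Then all its stalks have Weil numbers as Frobenius eigenvalues at all places above $p$.

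\bigskip
\noindent 2) The weights obey the bounds which the weight-monodromy conjecture predicts for local systems of geometric origin.

\begin{theorem}\label{thm:weights}
Let $\bL$ be mixed and geometrically irreducible of rank $n$. Let $w_1,\ldots,w_n$ be the weights of the Frobenius eigenvalues at a closed point $x$. Their mean $\mu$ is independent of $x$, and:

a) for every subset $I\subset\{1,\ldots,n\}$ with $r$ elements,
$$\Bigl|\sum_{i\in I}(w_i-\mu)\Bigr|\le r(n-r);$$

b) if $\bL$ is potentially crystalline at all closed points, then $w_i=\mu$ for all $i$.
\end{theorem}

The bounds in a) are attained by ${\rm Sym}^{n-1}$ of the Tate module of the Legendre family, at a point of multiplicative reduction.

\bigskip
\noindent 3) The Frobenius polynomials are defined over a number field.

\begin{theorem}\label{thm:field}
Let $X$ be projective and $\bL$ mixed. There are an alteration $X'\to X$ and a number field $F\subset\Qp$ such that, for every closed point $x$ of $X'$, the stalk $\bL_x$ is semistable and the characteristic polynomial of Frobenius on $D_\st(\bL_x)$ lies in $F[T]$.
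\end{theorem}

\noindent 4) The weight-monodromy property itself can fail, already in rank two.

\begin{theorem}\label{thm:example}
Let $p$ be odd and $\sqrt{-1}\in K$. On the complement of four suitable points of $\PP^1_K$ there is a mixed, geometrically irreducible local system of rank $2$ which is crystalline with weights $(-1,-1)$ at one point and crystalline with weights $(0,-2)$ at another.
\end{theorem}

The closest earlier results are the following.

i) Liu and Zhu \cite{LZ} prove that the de Rham property propagates from one point to all points. Petrov \cite{P1} proves \ref{thm:mixed} a) and c) with ``de Rham'' in place of ``mixed''. Neither result restricts the Frobenius eigenvalues.

ii) Over a number field, Petrov \cite{P2} shows that the representations in $\cO(\pi_1^\alg)$ have Weil numbers as Frobenius eigenvalues outside a finite set of places. This does not reach the places above $p$. For the unipotent completion of $\pi_1$ over a $p$-adic field, Betts and Litt \cite{BL} prove the weight-monodromy property.

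iii) If $X$ has good reduction and $\bL$ is crystalline, Abe's Langlands correspondence \cite{Ab} applies directly to the isocrystal of $\bL$. This is used for finiteness theorems in \cite{KYZ} and \cite{LY}.

\bigskip
\noindent In general the special fibre has many components. The isocrystal of an irreducible $\bL$ may be constant on each of them, so Abe's theorem alone says nothing about its eigenvalues. We use that theorem differently. On a curve, we sort the Frobenius eigenvalues at each point according to their class modulo Weil numbers. We show that the resulting projectors are the values of one horizontal endomorphism of $D_\dR(\bL)$. By the de Rham comparison theorem they then commute with the geometric monodromy. Similarly, a violation of the bounds in \ref{thm:weights} singles out a horizontal subbundle, and we turn it into a geometric subrepresentation.

Several ideas are borrowed. The decomposition of a sheaf over a finite field by classes of twists goes back to \cite{De}. The principle that a canonical decomposition on the de Rham side gives geometric endomorphisms is the one used in \cite{P1}. The lifting lemma \ref{lemma:lift} is a form of Dwork's trick. The passage from line bundles to characters in \ref{prop:irred} comes from \cite{DW} and \cite{He}, and the example uses rigid patching in the manner of Harbater and Raynaud.

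Chapter 2 contains the global arguments. It depends on one statement about semistable curves, \ref{prop:local}, which is proved in chapter 3 together with \ref{thm:field}. The monodromy theorem that we use is contained in the recent preprints \cite{DMY} and \cite{Du}. Only \ref{thm:field} needs it in dimension greater than one.

We do not obtain the remaining part of Deligne's conjecture, the existence of $\ell$-adic companions of $\bL$ on $X$. Nor do we prove that Frobenius is semisimple.

\section{Mixed local systems}

\subsection{Notations}

Let $\cO_K$, $\pi$ and $k$ be the ring of integers, a uniformizer and the residue field of $K$. We take $\Kbar=\Qp\subset\C_p$. A local system is defined over a finite extension $E\subset\Qp$ of $\Q_p$, which we enlarge whenever convenient. Ranks and tensor constructions are relative to $E$.

\subsubsection{Types and weights}\label{sec:types}

Let $q$ be a power of $p$ and $w\in\Z$. A {\em $q$-Weil number of weight $w$} is an algebraic $\alpha\in\Qp^\times$ which is a unit at all finite places not above $p$ and has all its complex absolute values equal to $q^{w/2}$. The group $\cW$ of Weil numbers of weight $0$ contains all roots of its elements. Hence $\Qp^\times/\cW$ is a $\Q$-vector space, which we write additively. Put
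$$\Lambda:=\bigl(\Qp^\times/\cW\bigr)\big/\,\Z\cdot[p^{1/2}].$$

A {\em $\varphi$-module} of degree $d$ is a finite free $\WW(\F_{p^d})[1/p]\otimes_{\Q_p}E$-module $M$ with a semilinear, $E$-linear bijection $\varphi$. The characteristic polynomial of $\varphi^d$ lies in $E[T]$, and its roots are the {\em eigenvalues} of $M$. The {\em type} of an eigenvalue $\alpha$ is the class of $\frac1d[\alpha]$ in $\Lambda$. It is zero if and only if $\alpha$ is a $p^d$-Weil number. For $\lambda\in\Lambda$, and $E$ large enough, let $\eps_\lambda(M)$ be the projector onto the sum of the generalized eigenspaces of type $\lambda$.

Suppose that all eigenvalues have type $0$. Let $w_1,\ldots,w_n$ be their weights and $\mu=\mu(M)$ their mean. For $\theta\in\{0,1\}$ and $I\subset\{1,\ldots,n\}$ put
$$F_\theta(I):=\sum_{i\in I}(\mu-w_i)-\theta\,|I|\,(n-|I|).$$
We have $F_\theta(I\cap I')+F_\theta(I\cup I')\ge F_\theta(I)+F_\theta(I')$. So there is a smallest subset $I_\theta$ at which $F_\theta$ is maximal. It is a proper subset, because $F_\theta$ vanishes on the empty set and on the whole set. Exchanging two indices shows that $I_\theta=\{i:w_i\le c\}$ for some $c$. Let $W^\theta(M)\subsetneq M$ be the corresponding sum of generalized eigenspaces. Considering also complements of subsets, we get
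\begin{equation}\label{eq:bound}
W^\theta(M)=0\quad\Longleftrightarrow\quad \Bigl|\sum_{i\in I}(w_i-\mu)\Bigr|\le\theta\,|I|\,(n-|I|)\ \hbox{ for all } I.
\end{equation}

These constructions commute with extensions of the finite field. An operator $N$ with $N\varphi=p\varphi N$ preserves types and lowers weights by $2$. It therefore commutes with $\eps_\lambda(M)$ and preserves $W^\theta(M)$.

Let $V$ be a de Rham representation of $G_K$. It is semistable over some finite Galois extension $K'$ by \cite{Be}. Its types and weights are by definition those of $D_\st(V|_{G_{K'}})$. The identification $D_\st(V|_{G_{K'}})\otimes_{K_0'}K'=D_\dR(V)\otimes_KK'$ and Galois descent give an endomorphism $\eps_\lambda(V)$ of $D_\dR(V)$. It does not depend on $K'$ or on the choice of uniformizer.

\begin{definition}
We say that $V$ is {\em mixed} if it is de Rham and all its types are $0$. In this case $\mu(V)$ and $W^\theta(V)\subset D_\dR(V)$ are defined in the same way.
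\end{definition}

Mixedness is preserved by subquotients, duals and tensor products. It can be checked after a finite extension of $K$.

\subsubsection{Known results on de Rham local systems}

We use the following theorems.\smallskip

(R1) \cite{LZ} A local system $\bL$ which is de Rham at one closed point is de Rham. It then has an associated filtered vector bundle with connection $D(\bL):=D_\dR(\bL)$ on $X^\an$. Its formation commutes with tensor operations and pull-back, and its fibre at $x$ is $D_\dR(\bL_x)$.\smallskip

(R2) \cite[Thm.~1.1, \S3.2]{DLLZ2} For $\bL$ de Rham, $D(\bL)$ has a functorial algebraic structure $D^\alg(\bL)$. The representation ${\rm H}^i(X_\Kbar,\bL)$ is de Rham, and its dimension over $\Q_p$ equals $\dim_K{\rm H}^i_\dR\bigl(X,D^\alg(\bL)\bigr)$. Suppose that $\bL$ has unipotent local monodromy along the boundary of a normal crossings compactification $\Xbar$. Then $D^\alg(\bL)$ extends to a filtered log connection $D_{\log}(\bL)$ on $\Xbar$ with nilpotent residues. It is the direct image of $\bL\otimes\cO{\mathbb B}_{\dR,\log}$ from the pro-Kummer \'etale site.\smallskip

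(R3) \cite{P1} If $\bL$ has only scalar endomorphisms on $X_\Kbar$, then its twist by some character of $G_K$ is de Rham. Every finite dimensional continuous subrepresentation of $\cO(\pi_1^\alg)$ is de Rham.\smallskip

(R4) \cite[Thm.~5.1]{DMY}, \cite[Thm.~1.4]{Du} Let $\bL$ be de Rham. Every point of the adic space $X^\an$ has an open neighbourhood $U$ with a finite \'etale surjection $U'\to U$ such that $\bL$ is semistable at all classical points of $U'$.

\subsection{Horizontality on curves}

\begin{lemma}\label{lemma:cover}
Let $\bL$ be de Rham and let $A\subset X^\an$ be a quasi-compact open. There is a finite Galois cover $X'\to X$, possibly ramified, with $X'$ normal, such that $\bL$ is semistable at all closed points of $X'$ over $A$.
\end{lemma}

\begin{proof}
This is the spreading out argument of \cite{DMY}. Take $U'\to U$ as in (R4). Shrinking $U$ around the given point, we may assume that $\cO(U')=\cO(U)[T]/(P)$ with $P$ monic of invertible discriminant. We may also assume that the elements of $K(X)$ without poles on $U$ are dense in $\cO(U)$. A small perturbation of $P$ does not change $U'$, so we can take $P\in K(X)[T]$.

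Finitely many such $U$ cover $A$. Let $X'$ be the normalization of $X$ in a splitting field of the corresponding polynomials. If $x'\in X'$ lies over $x\in U$, then $P$ has a root in $\cO_{X',x'}$. Thus $K(x')$ contains the residue field of a point of $U'$ over $x$.
\end{proof}

\begin{theorem}\label{thm:horizontal}
Let $X$ be a curve and let $\bL$ be de Rham.\smallskip

(1) The multiset of types of $\bL_x$ is independent of the closed point $x$. For every $\lambda\in\Lambda$ there is a horizontal endomorphism $\eps_\lambda$ of $D(\bL)$ with value $\eps_\lambda(\bL_x)$ at every $x$.\smallskip

(2) If all $\bL_x$ are mixed, then $\mu(\bL_x)$ is constant and the spaces $W^1(\bL_x)$ are the fibres of a horizontal subbundle of $D(\bL)$. If all $\bL_x$ are also potentially crystalline, the same holds for $W^0(\bL_x)$.
\end{theorem}

\begin{proof}
Suppose first that $X$ is affine, with smooth compactification $\Xbar$. Choose a finite map $f\colon\Xbar\to\PP^1$ with $f^{-1}(\infty)=\Xbar\setminus X$. The affinoids $A_m:=\{|f|\le|\pi|^{-m}\}$ exhaust $X^\an$. Fix $m$ and apply \ref{lemma:cover} to $A_{m+1}$.

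Consider the model of $\PP^1$ whose two components $\Gamma_m$ and $\Gamma_{m+1}$ correspond to the discs of radii $|\pi|^{-m}$ and $|\pi|^{-m-1}$. The smaller disc is the tube of $\Gamma_m$ minus the node. The larger disc is the tube of an open subset containing $\Gamma_m$. After a finite extension of $K$, the compactification of $X'$ has a strictly semistable model mapping to this model of $\PP^1$. The inverse images of $A_m\subset A_{m+1}$ are then the generic fibres of open formal subschemes $\fU\subset\fX$. A component of the special fibre which meets $\fU$ maps into $\Gamma_m$, so it lies entirely in $\fX$. Hence \ref{prop:local} applies to $\fU\subset\fX$. If $X$ is proper, we take $A_m=X^\an$ and $\fU=\fX$ instead.

We obtain $\eps_\lambda$, the locally constant function $\mu$ and the subbundles $W^\theta$ on a finite Galois cover of $A_m$. Their values at classical points are pulled back from $A_m$. For $\eps_\lambda$ and $\mu$, the trace divided by the degree gives horizontal sections on $A_m$ with the required values. The subbundles are Galois invariant, so they descend away from the branch points, and we extend them across these points by saturation.

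All these objects are determined by their values at classical points, so they glue as $m$ varies. The idempotents $\eps_\lambda$ have locally constant rank and $X^\an$ is connected. Hence the multiset of types is constant, and so is $\mu$.

The field of coefficients used so far may depend on $m$. But once $E$ contains the eigenvalues at one point, $\Gal(\Qp/E)$ fixes all the types which occur. It therefore fixes every $\eps_\lambda$, which is thus defined over $E$.
\end{proof}

\begin{lemma}\label{lemma:puncture}
Let $X$ be a curve and let $\bL$ be de Rham with unipotent local monodromy. Every horizontal section of $D(\bL)$ on $X^\an$ extends to a section of $D_{\log}(\bL)$ on $\Xbar$. Every horizontal line subbundle extends to a horizontal line subbundle of $D_{\log}(\bL)$ of degree $0$.
\end{lemma}

\begin{proof}
On a small disc around a puncture, the $p$-adic Fuchs theorem \cite[Ch.~13]{K3} gives a basis of $D_{\log}(\bL)$ in which the connection is $t\frac{d}{dt}+N$, with $N$ constant and nilpotent. A horizontal Laurent series $\sum f_jt^j$ satisfies $(j+N)f_j=0$ for all $j$, so it is constant. This and GAGA prove the first claim.

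A rank one subobject of a unipotent connection is trivial. So on the punctured disc a horizontal line is spanned by a constant vector killed by $N$. It extends with zero residue. A line bundle with a connection on $\Xbar$ has degree $0$.
\end{proof}

\subsection{Weil numbers}

We reduce to curves by the following standard fact. Let $x$ and $x'$ be closed points of $X$. After a finite extension of $K$, there is a smooth geometrically connected curve $C\subset X$ through $x$ and $x'$ on which $\bL$ has the same geometric monodromy group as on $X$. Indeed, this group is a compact $p$-adic Lie group, so its Frattini subgroup is open. It therefore suffices that one connected finite \'etale cover of $X_\Kbar$ stays connected over $C_\Kbar$. Bertini's theorem provides such a curve.

\begin{proposition}\label{prop:commute}
Let $\bL$ be de Rham. The multiset of types of $\bL_x$ is independent of the closed point $x$. Let $x\in X(K)$ and let $\cZ\subset\End(\bL_x)$ be the commutant of $\pi_1(X_\Kbar,x)$. Under the isomorphism $D_\dR(\bL_x)\otimes_KB_\dR\cong\bL_x\otimes_{\Q_p}B_\dR$ we have
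$$\eps_\lambda(\bL_x)\in\cZ\otimes_{\Q_p}B_\dR\qquad\hbox{for all }\lambda\in\Lambda.$$
\end{proposition}

\begin{proof}
We may assume that $X$ is a curve, and then \ref{thm:horizontal} applies. On some finite \'etale cover of $X$ the local monodromy is unipotent. There $\eps_\lambda$ is algebraic by \ref{lemma:puncture}. Hence $\eps_\lambda$ lies in ${\rm H}^0_\dR\bigl(X,D^\alg(\End\bL)\bigr)$.

The representation $\cZ={\rm H}^0(X_\Kbar,\End\bL)$ is de Rham, and it defines a geometrically constant subsystem of $\End\bL$. We get an inclusion
$$D_\dR(\cZ)\subset{\rm H}^0_\dR\bigl(X,D^\alg(\End\bL)\bigr).$$
The two sides have the same dimension by (R2). So $\eps_\lambda\in D_\dR(\cZ)$, and we evaluate at $x$.
\end{proof}

\begin{proof}(of \ref{thm:mixed}, except the claim on cohomology)

a) By (R3) we may assume that $\bL$ is de Rham. Let $x$ be a point, rational after extending $K$. Here $\cZ=E$, so $\eps_\lambda(\bL_x)$ is an idempotent of $E\otimes_{\Q_p}B_\dR$. Its rank on each factor of this ring is the number of eigenvalues of type $\lambda$. Hence it is $0$ or $1$. So only one type $\lambda$ occurs, the same at all points.

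The group $\cW$ is divisible and contains elements of non-zero valuation. Hence $\lambda$ is the class of some unit $c\in\overline{\Z}_p^\times$. We twist by the unramified character of $G_K$ whose eigenvalue is $c^{-[k:\F_p]}$.

b) The first assertion is contained in \ref{prop:commute}.

c) Let $V\subset\cO(\pi_1^\alg)$ be a finite dimensional subrepresentation. The span $\widetilde V$ of its right translates is a finite dimensional continuous representation of $\pi_1(X,x)=\pi_1(X_\Kbar,x)\rtimes G_K$. Thus $\widetilde V=\bL_x$ for a local system $\bL$, which is de Rham by (R3) and (R1).

Let $\cA\subset\End(\bL_x)$ be the span of the image of $\pi_1(X_\Kbar,x)$. It is stable under $G_K$. By \ref{prop:commute} the elements of $D_\dR(\cA)$ commute with all $\eps_\lambda(\bL_x)$. Over a field where $\bL_x$ is semistable we therefore have
$$D_\st(\cA)\subset\bigoplus_\lambda\End\bigl(\eps_\lambda D_\st(\bL_x)\bigr).$$
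All eigenvalues on the right are quotients of two numbers of the same type. So $\cA$ is mixed. The space of matrix coefficients of $\widetilde V$ is a subrepresentation of $\cO(\pi_1^\alg)$ isomorphic to $\cA^\vee$. It contains $V$, because $f(g)=(g\cdot f)(1)$. Hence $V$ is mixed.
\end{proof}

\subsubsection{Cohomology}

Call a representation {\em weakly mixed} if its irreducible subquotients are mixed. This property is stable under extensions. A weakly mixed de Rham representation is mixed. By (R2) and Poincar\'e duality, the rest of \ref{thm:mixed} b) follows from the next statement.

\begin{proposition}
Let $T$ be any variety over $K$ and let $\bL$ be a local system on $T$ with weakly mixed stalks at all closed points. Then ${\rm H}^i_c(T_\Kbar,\bL)$ is weakly mixed for all $i$.
\end{proposition}

\begin{proof}
We extend $K$ freely. Dimension $0$ is clear. Let $T$ be a smooth geometrically connected curve and $x\in T(K)$. The groups ${\rm H}^0$ and ${\rm H}^2$ are subquotients of Tate twists of $\bL_x$. The group ${\rm H}^1$ is a quotient of the space $Z^1$ of continuous cocycles $\pi_1(T_\Kbar,x)\to\bL_x$. This space is finite dimensional, since the group is topologically finitely generated.

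The coordinates of a cocycle are matrix coefficients of the extension which it defines. Hence $Z^1\subset V\otimes\bL_x$ for a finite dimensional continuous subrepresentation $V\subset\cO(\pi_1^\alg)$. By \ref{thm:mixed} c), ${\rm H}^1$ is weakly mixed. Duality gives the claim for ${\rm H}^i_c$.

In general we use induction on $\dim T$. By the excision sequence we may replace $T$ by a dense open subset. So we may assume that there is a smooth map $f\colon T\to T'$ of relative dimension one such that all ${\rm R}^jf_!\bL$ are lisse. Their stalks at closed points are weakly mixed, by proper base change and the case of curves. The Leray spectral sequence concludes the proof.
\end{proof}

\subsection{The bounds on the weights}

\begin{proposition}\label{prop:irred}
Let $X$ be a curve and let $\bL$ be de Rham. Let $D'\subset D(\bL)$ be a horizontal subbundle, locally free of rank $r$ over $\cO_{X^\an}\otimes_{\Q_p}E$. Then $\bL_x\otimes_E\C_p$ has a subspace of dimension $r$ stable under $\pi_1(X_\Kbar)$.
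\end{proposition}

\begin{proof}
Enlarge $K$ so that it contains the conjugates of $E$. In every bundle below we keep only the summand which corresponds to the inclusion $E\subset K$. Let $X_1\to X$ be a geometrically connected finite \'etale Galois cover on which the local monodromy is unipotent. Put $\bM:=\bigwedge^r\bL$. By \ref{lemma:puncture}, $\bigwedge^rD'$ extends to a horizontal line subbundle $\cN\subset D_{\log}(\bM)$ of degree $0$ on $\Xbar_1$.

Let $a$ be the largest integer with $\cN\subset\Fil^a$. The map $\cN\to\Gr^aD_{\log}(\bM)$ is non-zero. Its image is killed by the Higgs field $\Gr\nabla$, because $\nabla$ preserves $\cN$. By the Poincar\'e lemma \cite[\S2.4]{DLLZ2}, the kernel of the Higgs field on $\Gr^a\cO{\mathbb B}_{\dR,\log}$ is $\widehat\cO(a)$. So we obtain a non-zero map
$$s\colon\cN\otimes\widehat\cO\longrightarrow\bM\otimes_E\widehat\cO(a)$$
on the pro-Kummer \'etale site of $\Xbar_1$.

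Let $\widetilde X$ be the limit of the pointed connected finite Kummer \'etale covers of $\Xbar_{1,\C_p}$. The sheaf $\bM$ is trivial on $\widetilde X$. So is $\cN\otimes\widehat\cO$: on a smooth proper curve over $\C_p$, a line bundle of degree $0$ becomes trivial on the universal pro-finite \'etale cover (\cite{DW}, \cite{He}). Finally, the primitive comparison theorem \cite[\S6.2]{DLLZ1} says that ${\rm H}^0(Y,\cO^+/p^m)$ is almost equal to $\cO_{\C_p}/p^m$ for each cover $Y$ in the limit. Hence ${\rm H}^0(\widetilde X,\widehat\cO)=\C_p$.

It follows that $s$ determines a line in $\bigwedge^r(\bL_x\otimes_E\C_p)$. This line is stable under $\pi_1(X_\Kbar)$, since $D'$ is defined on $X$. In a local basis of $D'$ adapted to the filtration, the image under $s$ of a generator of $\cN$ is a wedge of $r$ sections of $\bL\otimes_E\Gr^\bullet\cO{\mathbb B}_\dR$. So the line satisfies the Pl\"ucker relations, and it comes from a stable subspace of dimension $r$.
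\end{proof}

\begin{proof}(of \ref{thm:weights})
We may assume that $X$ is a curve. Let $\theta=1$ in case a) and $\theta=0$ in case b). By \ref{thm:horizontal}(2), $\mu$ is constant and the spaces $W^\theta(\bL_x)$ form a horizontal subbundle of some rank $r<n$. Since $\bL$ is geometrically irreducible, \ref{prop:irred} gives $r=0$. We conclude by (\ref{eq:bound}).
\end{proof}

\subsection{Examples}

For an invertible function $f$, let ${\rm Kum}(f)$ be the extension of $\Z_p$ by $\Z_p(1)$ defined by the $p$-power roots of $f$.

\begin{proof}(of \ref{thm:example})
Let ${\mathbb T}$ be the $p$-adic Tate module of the family $y^2=x(x-1)(x-t)$ on $\PP^1\setminus\{0,1,\infty\}$. On $0<|t|<1$ the family is a Tate curve with parameter $s^2$, where $s=t/16+\cdots$ is a coordinate on the open unit disc. Thus ${\mathbb T}={\rm Kum}(s^2)$ there.

Take a second open unit disc with coordinate $u$, and put
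$$h(u):=\frac{u^2}{u-\pi}=u\,(1-\pi/u)^{-1}.$$
The equation $s=h(u)$ identifies the annuli $|\pi|<|u|<1$ and $|\pi|<|s|<1$. Glue the second disc to $\PP^1\setminus\{|s|\le|\pi|\}$ along them. The result is a smooth proper rigid curve, so it is algebraic. It has genus $0$, because the complement of the open $u$-disc is a closed disc.

Let $X$ be the complement in this curve of the four points $u=0$, $u=\pi$, $t=1$ and $t=\infty$. The local systems ${\mathbb T}$ and ${\rm Kum}(h^2)$ glue to a $\Z_p$-local system on $X^\an$. It is algebraic by the $p$-adic Riemann existence theorem \cite{Lu}. Let $\bL$ be its extension of scalars to $\Qp$.

Choose a point with $|t|=|t-1|=1$ where the elliptic curve has supersingular reduction. There $\bL$ is crystalline with weights $(-1,-1)$, so $\bL$ is mixed by \ref{thm:mixed} b). At $u=\pi+\pi^2$ we have $h(u)=(1+\pi)^2$, which is a unit. There $\bL$ is crystalline with weights $(0,-2)$.

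The local monodromy at $u=0$ is a non-trivial unipotent element. A geometrically stable line would have to be its fixed line. Being unique, it would be defined over $\Q_p$ and stable under $\pi_1(X)$. But the stalk at the supersingular point has both slopes equal to $-1/2$, so it is irreducible over $\Q_p$. Hence $\bL$ is geometrically irreducible.
\end{proof}

\begin{remark}
Unlike (R1), theorem \ref{thm:mixed} b) fails on affinoids. Take a non-trivial character $\rho\colon\pi_1({\mathbb A}^1_k)\to\Z_p$ which vanishes on the Frobenius at $0$. For $c\in1+p^2\Z_p$, the character $c^\rho$ gives a crystalline local system on the closed unit disc with trivial stalk at $0$. For all but countably many $c$, one of its stalks has a transcendental Frobenius eigenvalue.
\end{remark}

\section{Semistable local systems and their isocrystals}

\subsection{Isocrystals on curves over a finite field}

In this section isocrystals have coefficients in $\Qp$. Let $Y$ be a smooth proper connected curve over $k$, let $\Sigma\subset Y$ be a finite set of closed points, and put $Y^\circ:=Y\setminus\Sigma$. A {\em log $F$-isocrystal} on $(Y,\Sigma)$ means a convergent one with nilpotent residues. We recall three results.\smallskip

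(I1) \cite[Thm.~4.2.2]{Ab}, \cite[Thm.~VII.6]{La} An irreducible overconvergent $F$-isocrystal on $Y^\circ$ is a constant twist of one whose determinant has finite order. The latter has Weil numbers of weight $0$ as eigenvalues at all closed points. For every $\ell\ne p$ and every isomorphism $\Qp\cong\overline{\Q}_\ell$ it has a companion, that is, a lisse \'etale $\overline{\Q}_\ell$-sheaf with the same eigenvalues.\smallskip

(I2) \cite[Prop.~3.2.14, Thm.~6.4.5]{K2} Log $F$-isocrystals on $(Y,\Sigma)$ form an abelian category. Restriction to $Y^\circ$ identifies it with the category of overconvergent $F$-isocrystals with unipotent local monodromy. In particular, morphisms and subobjects extend uniquely from $Y^\circ$.\smallskip

(I3) Let $\cF$ be overconvergent on $Y^\circ$ and pure of weight $w$. Then ${\rm H}^i_{\rm rig}(Y^\circ,\cF)$ has weights $\ge w+i$ by \cite{K1}. If $\cF$ extends to a log $F$-isocrystal, then for $z\in\Sigma$ the $j$-th graded piece of the monodromy filtration of the residue on $\cF_z$ is pure of weight $w+j$ by \cite[Thm.~10.8]{Cr}.

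\begin{lemma}\label{lemma:coh}
Let $\cF$ be overconvergent on $Y^\circ$, with all eigenvalues at closed points of type $\lambda$. Then all eigenvalues on ${\rm H}^i_{\rm rig}(Y^\circ,\cF)$ and ${\rm H}^i_{{\rm rig},c}(Y^\circ,\cF)$ have type $\lambda$.
\end{lemma}

\begin{proof}
We may assume that $\cF$ is irreducible and, after a twist, that its determinant has finite order. Then $\lambda=0$. By Poincar\'e duality it suffices to treat cohomology with compact support. The groups ${\rm H}^0_c$ and ${\rm H}^2_c$ come from constant subobjects and quotients of $\cF$, so they have type $0$.

By the trace formula \cite{EL}, an eigenvalue on ${\rm H}^1_c$ either occurs on ${\rm H}^0_c\oplus{\rm H}^2_c$ or is a reciprocal zero of $L(\cF,T)$. This is also the $L$-function of every companion. By \cite[3.3.4]{De} its reciprocal zeros are algebraic and pure of integral weight. They are $\ell$-adic units under every isomorphism $\Qp\cong\overline{\Q}_\ell$, because companions are \'etale sheaves.
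\end{proof}

The next lemma explains the term $|I|(n-|I|)$ in the definition of $F_1$.

\begin{lemma}\label{lemma:strings}
Partition $\{1,\ldots,n\}$ into blocks on each of which the sequence $w=(w_i)$ is constant. Let $w'$ be obtained by replacing the entries $c,\ldots,c$ of each block, of size $b$, by
$$c-b+1,\ c-b+3,\ \ldots,\ c+b-1.$$
Then $w$ and $w'$ have the same mean and the same subset $I_1$, and $I_1$ is a union of blocks.
\end{lemma}

\begin{proof}
The means agree, and so do the two functions $F_1$ on unions of blocks. Fix a block and fix $I$ outside it. Let $j$ be the number of elements of $I$ in the block.

For $w$, the value $F_1(I)$ is a convex function of $j$. For $w'$, it is at most the value obtained by taking the $j$ lowest entries of the block. These contribute $j(\mu-c)+j(b-j)$. The term $-j^2$ here cancels the term $j^2$ in $-|I|(n-|I|)$, so this upper bound is affine in $j$.

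In both cases, for $0<j<b$, the value $F_1(I)$ is at most an average, with positive weights, of the values at $j=0$ and $j=b$. If $I$ maximizes $F_1$, then so does the smaller set with $j=0$. Hence the smallest maximizer is a union of blocks in both cases, and it is the same.
\end{proof}

\begin{proposition}\label{prop:component}
Let $\cF$ be a log $F$-isocrystal on $(Y,\Sigma)$.\smallskip

(1) For every $\lambda$ there is an endomorphism of $\cF$ which induces $\eps_\lambda(\cF_z)$ at all closed points $z\in Y$.\smallskip

(2) Suppose that all types are $0$. Then $\mu(\cF_z)$ is constant, and there is a subobject of $\cF$ with fibre $W^1(\cF_z)$ at all closed points $z\in Y$. If the residues of $\cF$ vanish, the same holds for $W^0$.
\end{proposition}

\begin{proof}
For overconvergent $F$-isocrystals $\cG$ and $\cG'$ on $Y^\circ$ there is an exact sequence
\begin{equation}\label{eq:ext}
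{\rm H}^0_{\rm rig}(Y^\circ,\cG^\vee\otimes\cG')_\varphi\longrightarrow\Ext^1(\cG,\cG')\longrightarrow{\rm H}^1_{\rm rig}(Y^\circ,\cG^\vee\otimes\cG')^\varphi.
\end{equation}

(1) By (I1) an irreducible object has a single type. If $\cG$ and $\cG'$ are irreducible of different types, the outer terms of (\ref{eq:ext}) vanish by \ref{lemma:coh}. So $\cF|_{Y^\circ}$ is a direct sum of objects of a single type each. By (I2) this extends to a decomposition $\cF=\bigoplus_\lambda\cF_\lambda$.

It remains to see that $(\cF_\lambda)_z$ has type $\lambda$ for $z\in\Sigma$. Let $N_z$ be the residue. Its kernel is the space of horizontal sections over the Robba ring at $z$. By \cite[\S9.5]{Cr} there is a Frobenius equivariant exact sequence
$${\rm H}^0_{\rm rig}(Y^\circ,\cF_\lambda)\longrightarrow\bigoplus_{z\in\Sigma}\Ker N_z\longrightarrow{\rm H}^1_{{\rm rig},c}(Y^\circ,\cF_\lambda).$$
So $\Ker N_z$ has type $\lambda$ by \ref{lemma:coh}. Finally, $N_z^j$ embeds $\Ker N_z^{j+1}/\Ker N_z^j$ into a Tate twist of $\Ker N_z$.

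(2) By (I1) the irreducible constituents of $\cF|_{Y^\circ}$ are pure. If $\cG'$ has larger weight than $\cG$, the outer terms of (\ref{eq:ext}) vanish by (I3). So $\cF|_{Y^\circ}$ has an increasing weight filtration, and it extends to $\cF$ by (I2). The sequence $w$ of weights is constant on $Y^\circ$. Hence there is one step $\cF'$ of the filtration with $\cF'_z=W^1(\cF_z)$ for all $z\in Y^\circ$.

Let $z\in\Sigma$. Apply (I3) to the graded pieces of the weight filtration. It shows that the weights of $\cF_z$ are obtained from $w$ as in \ref{lemma:strings}, with blocks given by the Jordan blocks of the residues on these pieces. By that lemma the mean is unchanged, and the weights of $\cF'_z$ are those indexed by the set $I_1$ of $\cF_z$. Thus $\cF'_z=W^1(\cF_z)$.

If the residues vanish, the weights of each graded piece are constant on all of $Y$. The claim for $W^0$ is then clear.
\end{proof}

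\subsection{The isocrystal of a semistable local system}\label{sec:charts}

Let $\fX$ be a quasi-compact, separated, strictly semistable formal curve over $\cO_K$. A {\em chart} is a connected open $\Spf(R)\subset\fX$ with an \'etale map to $\Spf\,\cO_K\langle T_1,T_2\rangle/(T_1T_2-\pi)$. We require that it contains at most one node and that each $T_i$ vanishes on at most one component.

We follow the notation of \cite{AI}. Let $\Rt$ be the formally \'etale lift of $R$ over $\WW(k)[\![Z]\!]\langle T_1,T_2\rangle/(T_1T_2-Z)$, with the Frobenius $T_i\mapsto T_i^p$. Let $\Rt_{\rm cris}$ be the $p$-adically completed divided power envelope of the map $\Rt\to R$ sending $Z$ to $\pi$. Put
$$S:=\Rt_{\rm cris}[1/p],\qquad\overline S:=(\Rt/Z\Rt)[1/p],\qquad J:=\Ker(S\to\overline S).$$
A closed point $z$ of the special fibre has a Teichm\"uller lift $\overline S\to\WW(k(z))[1/p]$. For an $S$-module $M$ we write $\overline M:=M/JM$, and $M_z$ for the fibre at this lift.

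Let $\bL$ be a local system with a lattice on the generic fibre of $\fX$, semistable at all classical points. By Guo and Yang \cite[Thm.~1.1]{GY} it is semistable: it is associated to an $F$-isocrystal $\cE$ on the log crystalline site of the special fibre. This isocrystal is functorial in $\bL$, so $E$ acts on it. We use the following properties; see \cite[\S2.4.5, \S3.6]{AI}, \cite[\S3.5, \S3.6]{DLMS} and \cite[\S4, \S5]{GY}.\smallskip

(S1) On a chart, $\cE$ is a finite projective $S$-module $M$ with an isomorphism $\varphi^*M\cong M$ and an integrable connection $\nabla=\nabla_1\,d\log T_1+\nabla_2\,d\log T_2$. One has $\nabla_i\varphi=p\varphi\nabla_i$.\smallskip

(S2) The base change $M\otimes_SR[1/p]$, with its connection, is $D(\bL)$.\smallskip

(S3) Association is compatible with pull-back to $\Spf\,\cO_{K(x)}$ for a classical point $x$. By Breuil's theorem \cite{Br}, recalled in \cite[\S2.1.1]{AI}, this has the following consequences. If $x$ specializes to $z$, then
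$$D_\st(\bL_x)\cong M_z\otimes_{\WW(k(z))}\WW(k(x))$$
as $\varphi$-modules. The monodromy operator is a non-zero multiple of $v(T_1(x))\nabla_1+v(T_2(x))\nabla_2$, where $v$ is the valuation. An endomorphism or a direct summand of $M$ which is compatible with $\varphi$ and $\nabla$ induces one of $D_\st(\bL_x)$ and one of $D(\bL)_x=D_\dR(\bL_x)$. These two correspond under $D_\st(\bL_x)\otimes K(x)\cong D_\dR(\bL_x)$.

\subsubsection{Lifting from $Z=0$}

\begin{lemma}\label{lemma:lift}
Let $M$ be a finite projective $S$-module with an isomorphism $\varphi^*M\cong M$.\smallskip

(1) If $m\in JM$ and $\varphi(m)=p^am$ for some $a\in\Z$, then $m=0$.\smallskip

(2) The map $M^{\varphi=1}\to\overline M^{\varphi=1}$ is bijective.\smallskip

(3) Every $\varphi$-stable direct summand $\overline W\subset\overline M$ lifts to a $\varphi$-stable direct summand of $M$.
\end{lemma}

\begin{proof}
Fix Banach norms. Call a sequence $(m_n)$ {\em negligible} if $C^n\|m_n\|\to0$ for every $C>0$. Let $e$ be the ramification index of $K$. The kernel of $\Rt_{\rm cris}\to\Rt/Z\Rt$ is topologically generated by the elements $Z^i/\lfloor i/e\rfloor!$ with $i\ge1$. The map $\varphi^n$ sends them into $\lfloor(p^n-1)/e\rfloor!\cdot\Rt_{\rm cris}$. Since $\varphi$ is bounded on $M$, the sequence $\bigl(\varphi^n(m)\bigr)$ is negligible for every $m\in JM$.

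This proves (1). If $m$ lifts a fixed element of $\overline M$, then $\varphi(m)-m\in JM$. So $\varphi^n(m)$ converges to a fixed lift, which is unique by (1). This proves (2).

(3) The ring $\End(M)$ satisfies the hypothesis of the lemma. Let $P_0\in\End(M)$ lift a projector onto $\overline W$, and put $P_n:=\varphi^n(P_0)$. Every $P_n$ reduces to a projector onto $\overline W$. So $P_0^2-P_0$ and $P_1P_0-P_0$ lie in $J\End(M)$, and the sequences $P_n^2-P_n$ and $P_{n+1}P_n-P_n$ are negligible. The norms $\|P_n\|$ grow at most exponentially.

For large $n$, Newton's method gives idempotents $Q_n\equiv P_n$ modulo $J$ with $Q_n-P_n$ negligible. Put $g_n:=1+Q_{n+1}Q_n-Q_n$. Then $g_n\equiv1$ modulo $J$, the sequence $g_n-1$ is negligible, and $g_nQ_n=Q_{n+1}Q_n$. For large $n$, the automorphism $g_n$ thus maps the image of $Q_n$ into that of $Q_{n+1}$. It maps onto it, since both are direct summands of the same rank.

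Let $G_n:=\lim_m g_m\cdots g_{n+1}g_n$. The idempotents $Q_n':=G_nQ_nG_n^{-1}$ all have the same image $W$, which lifts $\overline W$. The sequence $Q_n'-P_n$ is negligible, hence so is $\varphi(Q'_n)-Q'_{n+1}$. For $m\in W$ we have
$$\varphi(m)-Q'_{n+1}\varphi(m)=\bigl(\varphi(Q_n')-Q'_{n+1}\bigr)\varphi(m)\longrightarrow0.$$
Since $W$ is closed, $\varphi(m)\in W$.
\end{proof}

\subsubsection{Horizontality on a semistable curve}

\begin{proposition}\label{prop:local}
Let $\fX$ and $\bL$ be as in \S\ref{sec:charts}. Let $\fU\subset\fX$ be an open such that every component of the special fibre of $\fX$ which meets $\fU$ is proper. On the generic fibre of $\fU$ the following hold, after enlarging $E$.\smallskip

(1) Only finitely many types occur. For every $\lambda$, the projectors $\eps_\lambda(\bL_x)$ at the classical points are the values of a horizontal endomorphism of $D(\bL)$.\smallskip

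(2) If $\bL$ is mixed at all classical points of $\fX$, then $\mu(\bL_x)$ is locally constant and the $W^1(\bL_x)$ are the fibres of a horizontal subbundle. If $\bL$ is also crystalline at all these points, the same holds for $W^0$.
\end{proposition}

\begin{proof}
{\it Step 1: restriction to a component.} Let $Y$ be a proper component and $\Sigma$ its set of nodes. Along $Y^\circ$ the log structure comes from the base. So the base change of $\cE|_{Y^\circ}$ to $Z=0$ is a convergent $F$-isocrystal on $Y^\circ$.

Take a chart in which $Y$ is given by $T_2=0$, and put $M_Y:=\overline M/T_2\overline M$. On $M_Y$ the operator $\nabla_2$ is linear. Relative to $Z$ we have $d\log T_2=-d\log T_1$. So the isocrystal on $Y^\circ$ is the restriction of $M_Y$ with the connection
$$(\nabla_1-\nabla_2)\,d\log T_1.$$
This is a log connection with Frobenius structure on the whole of $M_Y$. Its residue is nilpotent, because $\nabla_i\varphi=p\varphi\nabla_i$. Using one chart at each node, we extend the isocrystal to a log $F$-isocrystal $\cF_Y$ on $(Y,\Sigma)$. Its fibre at any closed point $z$ is the $\varphi$-module $M_z$.\smallskip

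{\it Step 2: the projectors.} Apply \ref{prop:component}(1) to the finitely many $\cF_Y$. Only finitely many types occur, and we enlarge $E$ so that all the endomorphisms are defined over it. On a chart contained in $\fU$ we get an endomorphism of $M_Y$ which commutes with $\varphi$ and $\nabla_1-\nabla_2$, and which induces $\eps_\lambda(M_z)$ for every $z$. It commutes with $\nabla_2$ on every $M_z$. As Teichm\"uller points are Zariski dense, it commutes with $\nabla_2$ on $M_Y$.

If the chart contains a node $z\in Y\cap Y'$, then
$$\overline M=M_Y\times_{M_z}M_{Y'}.$$
The endomorphisms of $M_Y$ and $M_{Y'}$ both induce $\eps_\lambda(M_z)$, so they glue. In all cases we get an endomorphism of $\overline M$ commuting with $\varphi$, $\nabla_1$ and $\nabla_2$.

By \ref{lemma:lift}(2) it lifts to some $\eps\in\End(M)^{\varphi=1}$. The commutator $[\nabla_i,\eps]$ lies in $J\End(M)$, and $\varphi$ multiplies it by $p^{-1}$. So it vanishes by \ref{lemma:lift}(1). By (S2) and (S3), $\eps$ induces a horizontal endomorphism of $D(\bL)$ on the chart, with value $\eps_\lambda(\bL_x)$ at every classical point $x$. These values determine it, so the endomorphisms on different charts glue. This proves (1).\smallskip

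{\it Step 3: the subbundles.} Every closed point of $Y$ is the specialization of a classical point. So under the hypothesis of (2) all types of $\cF_Y$ are $0$. Suppose in addition that $\bL$ is crystalline at all classical points, and let $z$ be a node. The points specializing to $z$ realize different ratios $v(T_1)/v(T_2)$. By (S3) we get $\nabla_1=\nabla_2=0$ on $M_z$, so the residues of $\cF_Y$ vanish.

Hence \ref{prop:component}(2) applies, with $\theta=1$ in general and also with $\theta=0$ in the crystalline case. It shows that $\mu$ is constant on each connected component of $\fU$. It also gives a direct summand of $M_Y$ with fibres $W^\theta(M_z)$, which is defined over $E$ by Galois invariance. As in Step 2, these summands are stable under $\nabla_2$ and agree at the nodes. They glue to a direct summand $\overline W\subset\overline M$ stable under $\varphi$, $\nabla_1$ and $\nabla_2$.

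Let $W\subset M$ be a lift as in \ref{lemma:lift}(3). The linear map $W\to M/W$ induced by $\nabla_i$ lies in $J\Hom(W,M/W)$, and $\varphi$ multiplies it by $p^{-1}$. So it vanishes, and $W$ is horizontal. We conclude by (S2) and (S3) as before.
\end{proof}

\subsection{The field of Frobenius polynomials}

We use the following consequence of the theory of companions in any dimension (\cite{AE}, \cite{K4}). If an overconvergent $F$-isocrystal on a smooth variety over a finite field has algebraic eigenvalues at all closed points, then its Frobenius polynomials have coefficients in one number field.

\begin{proof}(of \ref{thm:field})
Apply \ref{lemma:cover} with $A=X^\an$, and then de Jong's theorem \cite{dJ}. After a finite extension of $K$ we get an alteration $X'\to X$, with a projective strictly semistable model, such that $\bL$ is semistable at all closed points of $X'$. By \cite[Thm.~1.1]{GY}, $\bL$ is associated to a log $F$-isocrystal $\cE$ on the special fibre. The description of \S\ref{sec:charts} holds in this setting, with charts $T_1\cdots T_m=\pi$ and some further invertible coordinates.

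Let $Y$ be a closed stratum of the special fibre, given in a chart by $T_i=0$ for $i\in I$. It is smooth and proper, and the smaller strata form a normal crossings divisor $\partial Y$ on it. Put $M_Y:=\overline M/(T_i)_{i\in I}\overline M$. The operators $\nabla_i$ for $i\in I$ are commuting, nilpotent, horizontal linear endomorphisms of $M_Y$.

Filter $M_Y$ by the submodules killed by all products of $j$ of these operators, for $j\ge0$. The filtration is stable under $\varphi$ and $\nabla$. Its graded pieces are locally free, because log connections with nilpotent residues form an abelian category \cite[Prop.~3.2.14]{K2}. The isomorphisms between different charts are given by logarithmic Taylor series. On the graded pieces, all terms involving $\nabla_i$ with $i\in I$ vanish, and what remains is the Taylor series for $(Y,\partial Y)$.

So the graded pieces glue to a log $F$-isocrystal on $(Y,\partial Y)$. Its restriction to $Y\setminus\partial Y$ is overconvergent and has the same Frobenius polynomials as the modules $M_z$. By (S3) the eigenvalues are algebraic, since $\bL$ is mixed. Hence these polynomials are defined over a number field.

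There are finitely many strata, so one number field $F$ works for all $z$. Finally, if $x$ specializes to $z$, the eigenvalues of $D_\st(\bL_x)$ are the $[k(x):k(z)]$-th powers of those of $M_z$.
\end{proof}

\section{List of Symbols}

\noindent $\cW$, $\Lambda$ Weil numbers of weight $0$ and the group of types, \S\ref{sec:types}

\noindent $\eps_\lambda$ projector onto the part of type $\lambda$, \S\ref{sec:types}

\noindent $\mu$, $F_\theta$, $I_\theta$, $W^\theta$ mean weight and the data detecting the weight bounds, \S\ref{sec:types}

\noindent $D(\bL)$, $D^\alg(\bL)$, $D_{\log}(\bL)$ connections of a de Rham local system, (R1) and (R2)

\noindent $\Rt$, $\Rt_{\rm cris}$, $S$, $\overline S$, $J$ rings and ideal attached to a chart, \S\ref{sec:charts}

\noindent $\cE$, $M$, $\overline M$, $M_z$ isocrystal of a semistable local system and its values, \S\ref{sec:charts}

\noindent $M_Y$, $\cF_Y$ restriction to a component, \ref{prop:local}

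\end{document}
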